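\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\av}{av}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}

\begin{document}

\title{Ringel's conjecture for arbitrary families of trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for all large $n$, every family of trees with at most $(n-1)/2$ edges each and at most $\binom n2$ edges in total can be packed edge-disjointly into $K_n$. The trees may differ in shape and in size, and their degrees are unrestricted. This confirms, for large $n$, a conjecture of B\"ottcher, Hladk\'y, Piguet and Taraz. The case of $n$ identical trees is Ringel's conjecture, which was proved for large $n$ by Montgomery, Pokrovskiy and Sudakov and by Keevash and Staden. For $n$ different trees of equal size, the result was known when the maximum degree is $O(n/\log n)$.
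\end{abstract}

\maketitle

\section{Introduction}

\subsection{Packings and decompositions into trees}
Graphs $H_1,\dots,H_s$ \emph{pack} into $G$ if $G$ contains edge-disjoint copies of them. They \emph{decompose} $G$ if in addition these copies use every edge. Decompositions of large complete graphs into copies of a fixed graph are described by Wilson's theorem~\cite{Wil}. For graphs whose size grows with the host, the subject has been shaped by two problems on trees. Ringel~\cite{Rin} conjectured in 1963 that $2m+1$ copies of any tree with $m$ edges decompose $K_{2m+1}$. Gy\'arf\'as and Lehel~\cite{GL} asked whether any trees with $1,2,\dots,n$ vertices decompose $K_n$. The following conjecture takes its bound on the sizes from the first problem and, like the second, allows the trees to be unrelated.

\begin{conj}[B\"ottcher, Hladk\'y, Piguet and Taraz~\cite{BHPT}]\label{conj}
Every family of trees with at most $m$ edges each and at most $\binom{2m+1}{2}$ edges in total packs into $K_{2m+1}$.
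\end{conj}

An approximate version for trees of bounded degree was proved in~\cite{BHPT}. After extensions in~\cite{FLM,MRS}, Kim, K\"uhn, Osthus and Tyomkyn~\cite{KKOT} obtained approximate decompositions into arbitrary graphs of bounded degree. Joos, Kim, K\"uhn and Osthus~\cite{JKKO} used their blow-up lemma to prove all three conjectures for large trees of bounded degree.

Further progress has gone in two directions. One line of work~\cite{ABCHPT,ABCT,ABHP,FS} allows different trees but limits their degrees. In particular, Allen, B\"ottcher, Clemens, Hladk\'y, Piguet and Taraz~\cite{ABCHPT} showed that any $2m+1$ trees with $m$ edges and maximum degree at most $cm/\log m$ decompose $K_{2m+1}$, where $c$ is a small constant and $m$ is large. The other line allows all degrees but needs identical trees. Here Montgomery, Pokrovskiy and Sudakov~\cite{MPS} and Keevash and Staden~\cite{KS} proved Ringel's conjecture for large $m$. As noted in~\cite{ABCHPT}, these two results do not cover families of different trees. Our main result removes both restrictions.

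\begin{thm}\label{main}
There is $n_0$ such that the following holds for all $n\ge n_0$. If $T_1,\dots,T_s$ are trees with $e(T_t)\le (n-1)/2$ for all $t\in[s]$ and $\sum_t e(T_t)\le\binom n2$, then $T_1,\dots,T_s$ pack into $K_n$.
\end{thm}

So Conjecture~\ref{conj} holds for all large $m$. The constant $1/2$ is best possible. Indeed, stars with $(1/2+\eps)n$ edges need distinct centres, so any packing of such stars misses all edges inside a set of $\Omega(n)$ vertices. We use none of the packing theorems above, so we also obtain a new proof of Ringel's conjecture for large $m$.

\subsection{Stiff and flexible edges}
Fix a small constant $c>0$. An edge of a tree is \emph{$n$-stiff} if it joins a leaf to a vertex which is adjacent to at least $n^{1-c}$ leaves. All other edges are \emph{$n$-flexible}. Our second result deals with families in which a positive proportion of the edges are flexible. In this case the trees may be slightly larger, and we can spread out a few chosen vertices. Both features are needed when we treat the remaining families in Theorem~\ref{stiff}.

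\begin{thm}\label{flex}
For every $\lambda>0$ there is $\eta>0$ such that the following holds for all $0<c\le 1/100$ and all sufficiently large $n$. Let $T_1,\dots,T_s$ be trees with $s\le 3n$, with $e(T_t)\le(1/2+\eta)n$ for all $t$, and with $\sum_te(T_t)=\binom n2$. Suppose that at least $\lambda n^2$ of their edges are $n$-flexible, and that at most $\eta^{-1}$ vertices of each tree are marked. Then $T_1,\dots,T_s$ decompose $K_n$ in such a way that each vertex of $K_n$ receives at most $\eta^{-2}$ marked vertices. The constant $\eta$ may be taken arbitrarily small.
\end{thm}

\subsection{Related results and open questions}
We do not prove the conjecture of Gy\'arf\'as and Lehel. It is known for large $n$ and maximum degree at most $cn/\log n$~\cite{ABCHPT}, and Janzer and Montgomery~\cite{JM} showed that linearly many of the largest trees can always be packed. Adding a spanning star turns a counterexample for $n$ into one for $n+1$, so a proof for all large $n$ would have to settle the small cases too. Theorem~\ref{main} does give the following relative of it.

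\begin{cor}
For large $n$, any four sequences of trees with $1,2,\dots,n$ vertices pack together into $K_{2n}$.
\end{cor}

It would be interesting to extend Theorem~\ref{main} to quasi-random hosts. For identical trees this was done in~\cite{KS}.

\subsection{Organization of the paper}
Section~\ref{sec:sketch} outlines the proof and Section~\ref{sec:tools} lists the tools. Section~\ref{sec:frac} solves a fractional version of the problem. In Section~\ref{sec:approx} we turn this solution into an approximate packing, which we complete in Section~\ref{sec:complete} to prove Theorem~\ref{flex}. Section~\ref{sec:stiff} treats families with few flexible edges. Theorem~\ref{main} is deduced in Section~\ref{sec:end}.

\section{Sketch of the method}\label{sec:sketch}

When the trees are identical, each vertex of high degree can be sent once to every vertex of $K_n$, and then all host vertices carry the same load. For different trees the loads cannot in general be made even approximately equal.

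Suppose first that many edges are flexible. We place the vertices of high degree greedily, largest first. Then almost all loads are at most about $n/2$, or almost all lie within a factor of about two of each other. In both situations we find a fractional packing of the remaining edges which compensates for the unequal loads. We round it by a random bipartite matching at the vertices of high degree, and by a hypergraph matching elsewhere.

The resulting approximate packing contains many leaves, or many vertices of degree two, which can be moved. If they are leaves, we orient the unused edges so that each host vertex has as many out-edges as it has missing leaves. An out-edge may lead to a vertex which the relevant tree has already used. We resolve all such conflicts at once by exchanges with embedded leaves. For vertices of degree two, we pair up the host vertices and put the two neighbours of each movable vertex on a pair. After covering the unstructured part of the leftover by paths of length three, we can treat these vertices exactly like leaves.

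If almost all edges are stiff, we sort most trees into blocks of about $\sqrt n$ similar trees or pairs of trees, and place each block cyclically. The last leaves are assigned by list edge colouring. The trees outside the blocks must cover a small clique exactly, and for this we use Theorem~\ref{flex} on a smaller scale.

Several ideas come from earlier work. The distinction between large stars, scattered leaves and bare paths appears in~\cite{KS,MPS}, as do cyclic shifts for vertices of high degree. Finishing with leaves by orienting the leftover goes back to~\cite{ABCT,JKKO}. Bare paths are anchored at fixed pairs of host vertices in~\cite{ABCHPT}, and a related device is used in~\cite{KS}. Both papers correct parities with vertices of odd degree. Pseudorandom hypergraph matchings are applied to packing problems in~\cite{EJ,KS}, and our sparse reserve plays the role of the patching graph of~\cite{KKOT}.

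\section{Notation and tools}\label{sec:tools}

\subsection{Notation}
The vertex set of $K_n$ is $V=[n]$, and $\av_x$ denotes the average over $x\in V$. We write $a\ll b$ if $a$ is sufficiently small in terms of $b$. Terms $o(\cdot)$ refer to $n\to\infty$ with all constants fixed. We ignore rounding where it does not matter.

A \emph{partial packing} maps some vertices of each tree injectively into $V$, in such a way that the tree edges with both ends embedded have distinct images. These images are the \emph{used} edges.

A set of vertices of a rooted tree is \emph{closed} if it contains the root and the lowest common ancestor of any two of its members. Every set $X$ lies in a closed set of size at most $2|X|+1$. A vertex outside a closed set has at most one child in it. So if the embedded set is closed or empty and we embed further vertices from the root downwards, then each has at most two embedded neighbours at its turn.

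\subsection{Probabilistic estimates}
Besides Chernoff's bounds for binomial and hypergeometric variables, we use the following two standard inequalities.

\begin{lemma}\label{chernoff}
Let $X_1,\dots,X_m\in[0,C]$ be adapted to a filtration, and let $Y$ be the sum of their conditional expectations given the past. For $0<\xi\le1$ and $a>0$, the probability that $|\sum X_i-Y|\ge\xi Y+a$ is at most $2e^{-\xi a/C}$.
\end{lemma}
\begin{proof}
For $r=\pm\xi$, the variable $\exp((r\sum X_i-(e^r-1)Y)/C)$ has expectation at most $1$. Apply Markov's inequality.
\end{proof}

\begin{lemma}[McDiarmid~\cite{McD}]\label{mcd}
Let $X$ be a function of independent variables, and suppose that changing the $i$th one changes $X$ by at most $c_i$. Then $\mathbb P[|X-\mathbb EX|\ge a]\le2\exp(-2a^2/\sum c_i^2)$.
\end{lemma}

\begin{thm}[Ehard, Glock and Joos~\cite{EGJ}]\label{egj}
Let $r\ge2$, $0<\delta<1$ and $\eps=\delta/(50r^2)$, and let $\Delta$ be large. Let $H$ be an $r$-uniform hypergraph with degrees at most $\Delta$, codegrees at most $\Delta^{1-\delta}$ and at most $\exp(\Delta^{\eps^2})$ edges. Given at most $\exp(\Delta^{\eps^2})$ functions $g\colon E(H)\to[0,1]$ with $g(E(H))\ge\Delta^{1+\delta}$, there is a matching $\mathcal M$ with $g(\mathcal M)=(1\pm\Delta^{-\eps})g(E(H))/\Delta$ for each of them.
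\end{thm}

\begin{cor}\label{nibble}
Fix $C$ and $0<\beta<1$. Let $H$ be a hypergraph with at most $n^C$ edges, each of size at most $C$, and with edge weights $\omega\ge0$. Suppose that all weighted degrees are at most $1$ and all weighted codegrees are at most $n^{-\beta}$. Given at most $n^C$ functions $g\colon E(H)\to[0,C]$, there is a matching $\mathcal M$ with $g(\mathcal M)=(1+o(1))\sum_e\omega(e)g(e)+o(n)$ for each of them.
\end{cor}
\begin{proof}
Put $\Delta=n^{C+1}$. Replace each edge $e$ by $\lfloor\Delta\omega(e)\rfloor$ copies, each padded to size $C+1$ with private new vertices. Add $\Delta n^{\beta}$ isolated edges, and extend each $g/C$ by $1$ on these. Apply Theorem~\ref{egj} with $\delta=\beta/(C+1)$ to these functions and to the indicator function of the isolated edges.
\end{proof}

\subsection{Graph theory tools}
The next theorem extends Galvin's theorem~\cite{Gal}.

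\begin{thm}[Borodin, Kostochka and Woodall~\cite{BKW}]\label{bkw}
If each edge $xy$ of a bipartite multigraph has a list of at least $\max\{d(x),d(y)\}$ colours, then there is a proper edge colouring from these lists.
\end{thm}

\begin{thm}[Haxell~\cite{Hax}]\label{haxell}
Let $H$ be a hypergraph on $A\,\dot\cup\,B$ in which each edge has one vertex in $A$ and three in $B$. Suppose that for every nonempty $S\subseteq A$, no set of at most $5|S|$ vertices of $B$ meets all the edges which meet $S$. Then $H$ has a matching covering $A$.
\end{thm}

\begin{lemma}\label{flow}
Let $D$ be a digraph in which every ordered pair of distinct vertices is joined by at least $k$ directed paths of length two. Let $g\colon V(D)\to\mathbb Z$ have sum zero and satisfy $|g|\le k/2$. Then one can reverse some arcs so that the out-degree of each $v$ decreases by exactly $g(v)$.
\end{lemma}
\begin{proof}
By the integral max-flow min-cut theorem, it suffices that each set $S$ is left by at least $g(S)$ arcs. Each such arc lies in at most $|V(D)|$ paths of length two from $S$ to $\overline S$. So there are at least $k|S||\overline S|/|V(D)|\ge k\min\{|S|,|\overline S|\}/2\ge g(S)$ of them.
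\end{proof}

\begin{lemma}\label{correct}
Let $G$ be a graph with at most $n$ vertices and minimum degree at least $0.9n$, and let $g\colon V(G)\to[-C,C]$. Then there are real edge weights of absolute value at most $5C/n$ whose sum at each vertex $u$ is $g(u)$.
\end{lemma}
\begin{proof}
Give $uv$ the weight $(g(u)+g(v)-\bar g)/|V(G)|$, where $\bar g$ is the mean of $g$. The sum at $u$ differs from $g(u)$ by at most $C/3$. Repeat with the error in place of $g$, and sum the resulting geometric series.
\end{proof}

\begin{lemma}\label{greedy}
Suppose $1/n\ll\eps\ll\kappa$. Consider a partial packing, a graph $G$ of unused edges, and a sequence of unembedded \emph{new} vertices, each with a target set. Suppose that the following hold.
\begin{itemize}
\item[(i)] The new vertices have degrees at most $\eps n$, with sum at most $\eps n^2$. For each $x\in V$, at most $\eps n$ edges join new vertices to vertices embedded at $x$.
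\item[(ii)] Each new vertex has at most two neighbours which are embedded or precede it. However the preceding vertices are embedded in their target sets, its own target set contains at least $\kappa n$ vertices which are unused by its tree and are adjacent in $G$ to the images of these neighbours.
\end{itemize}
Then the new vertices can be embedded in their target sets using only edges of $G$, and at most $3\sqrt\eps n$ of these at each vertex.
\end{lemma}
\begin{proof}
Call $x\in V$ full once the degrees of the new vertices embedded at $x$ sum to more than $\sqrt\eps n$. At most $\sqrt\eps n$ vertices become full. Embed greedily, avoiding full vertices. Then at most $3\sqrt\eps n$ edges are used at each vertex, so at most $7\sqrt\eps n$ of the $\kappa n$ candidates are ever excluded.
\end{proof}

\begin{lemma}\label{cut}
Suppose $1/n\ll1/M\ll\delta$. Let $T$ be a rooted tree with at most $n$ vertices, and let $B\subseteq V(T)$ with $|B|\le n/M$. Then there are disjoint sets $W,S\subseteq V(T)$ of size at most $\delta n$, where $W$ contains $B$ and the root, with the following properties.
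\begin{itemize}
\item[(i)] Each component of $T-W-S$ has at most $M$ vertices. It is left by one edge from its top vertex to a parent in $W$, by at most one edge to $S$, and by no other edge.
\item[(ii)] Each component of $T[S]$ has at most $M$ vertices and is left by two edges, one of which goes to $W$.
\end{itemize}
\end{lemma}
\begin{proof}
Repeatedly choose a lowest vertex whose remaining subtree has more than $M$ vertices, and remove this subtree. Let $W_0$ be a closed set of size at most $5n/M$ containing $B$ and the chosen vertices. Each component $C$ of $T-W_0$ has at most $M$ vertices and at most one child in $W_0$. If it has such a child, let $Q$ be the path in $C$ from the parent of this child to the top of $C$.

If $|Q|\le1/\delta$, add $Q$ to $W_0$. Otherwise, one of the lowest $1/\delta$ vertices $u$ of $Q$ lies in a component of $C-E(Q)$ with at most $\delta|C|$ vertices. Put this component into $S$, and add the part of $Q$ below $u$ to $W_0$. The resulting set $W$ has size at most $5(1+1/\delta)n/M\le\delta n$.
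\end{proof}

\section{Fractional packings}\label{sec:frac}

In the following lemma, $n\ell(x)$ should be thought of as the number of small subtrees hanging from the high degree vertices placed at $x$, and $nf(x)$ as the number of edges inside these subtrees. Their vertices will be distributed with density $\pi_x$ and their edges with density $K_x$. Condition (F2) says that each edge of $K_n$ is used once. The bound $\pi_x\le2-\alpha$ ensures that a tree with about $n/2$ vertices uses each host vertex less than once on average.

\begin{lemma}\label{plan}
Suppose $1/n\ll\alpha\ll\gamma\ll\lambda\le 1$ and $a\ge0$. Let $\ell\colon V\to[a,1-\lambda/4]$ and $f\colon V\to[0,\infty)$ satisfy $\av\ell+\av f=1/2$ and $\av f\ge\lambda/3$. Let $V^+$ be the set of $x$ with $\ell(x)>\max\{1/2,2a\}+\gamma$, and suppose that $\sum_{x\in V^+}(1+f(x))=o(n)$. Then for each $x\in V$ there are a function $\pi_x\colon V\to[\alpha,2-\alpha]$ and a symmetric function $K_x\colon V^2\to[\alpha,1/\alpha]$ such that the following hold.
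\begin{itemize}
\item[(F1)] $\av\pi_x=1+o(1)$ and $\av_vK_x(u,v)=\pi_x(u)+o(1)$.
\item[(F2)] $\ell(u)\pi_u(v)+\ell(v)\pi_v(u)+2\av_x f(x)K_x(u,v)=1+o(1)$, unless $u,v\in V^+$.
\item[(F3)] If $u,u'\notin V^+$ and $\ell(u)=\ell(u')+o(1)$, then $\pi_x(u)=\pi_x(u')+o(1)$ and $K_x(u,v)=K_x(u',v)+o(1)$.
\end{itemize}
\end{lemma}
\begin{proof}
We first work on $V\setminus V^+$, and take all averages over this set. Put $\bar\ell=\av\ell$. After multiplying $f$ by $1+o(1)$, we have $F:=\av f=1/2-\bar\ell\ge\lambda/4$.

\emph{Case 1: $a\le1/4$.} Put $q=1-2\ell$, so that $-2\gamma\le q\le1$ and $\av q=2F$. For all $x$, let
\[
\pi_x(v)=\frac{1+q(v)}{1+2F},\qquad K_x(u,v)=\frac{2F+q(u)q(v)}{2F(1+2F)}.
\]
Then $\ell(u)\pi_u(v)+\ell(v)\pi_v(u)=(1-q(u)q(v))/(1+2F)$, which gives (F2). The other requirements are immediate.

\emph{Case 2: $a>1/4$.} Put $q=\ell-\bar\ell$, so that $-a\le q\le a+\gamma$. For a function $\psi$ with values in $[0,1/a]$, let
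\[
G_1=\av f\psi,\qquad G_2=\av f\psi^2,\qquad r=1-2G_1+G_2q.
\]
By Brouwer's theorem there is such a $\psi$ with $\psi=\min\{1/a,\max\{0,r/\ell\}\}$. We claim that $\psi=r/\ell$. Since $G_2\le G_1/a$, we have $1-3G_1\le r\le1-G_1/2$. In particular $r/\ell\le1/a$. Suppose that $r$ is negative somewhere. Then $r\le G_2(\ell-a)\le2G_2\ell/3$ everywhere. As $F<1/4$ and $\psi<4$, this gives $\max\psi\le2G_2/3\le\frac23\max\psi$. So $\psi=0$ and $r=1$, a contradiction.

If $G_1\le1/6$, then $\psi\ge r\ge1/2$ and hence $G_1\ge F/2$. So in any case $G_1\ge\lambda/8$, and $|\psi(x)q(v)|\le(1-\lambda/16)(1+4\gamma)\le1-\lambda/20$. Let
\[
\pi_x(v)=1-\psi(x)q(v),\qquad K_x(u,v)=\pi_x(u)\pi_x(v).
\]
These satisfy the required bounds, (F1) and (F3). The left side of (F2) equals
\[
1+(1-2G_1)(q(u)+q(v))+2G_2q(u)q(v)-r(u)q(v)-r(v)q(u)=1.
\]

It remains to treat $z\in V^+$. Let $\tau_z=(1-\ell(z))/(1-\bar\ell)$, so that $\lambda/4\le\tau_z\le1/(1+2F)$. For $v\notin V^+$ let $D(v)=\ell(v)+2\av_xf(x)\pi_x(v)$. Then $\av D=1-\bar\ell$, and averaging (F2) over $u$ shows that $D\le1$. For $x,v\notin V^+$ and $z,z'\in V^+$, put
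\[
\pi_x(z)=\tau_z,\qquad \pi_z(v)=\frac{1-\tau_zD(v)}{\ell(z)},\qquad\pi_z(z')=1.
\]
Whenever one of $x,u,v$ lies in $V^+$, put $K_x(u,v)=\pi_x(u)\pi_x(v)$. We have $\av\pi_z=1$, and (F2) holds for the pair $z,v$ by construction. The bounds on $\pi_z$ follow from $\ell(z)>1/2+\gamma$. Including $V^+$ in the averages changes them by $o(1)$.
\end{proof}

\section{An approximate packing with movable vertices}\label{sec:approx}

\subsection{Statement and discussion}
In Sections~\ref{sec:approx} and~\ref{sec:complete} the trees are as in Theorem~\ref{flex}. Choose $\eta\ll\alpha\ll\gamma\ll\lambda$. For each $\mu\ll\eta$ fix constants
\[
1/M\ll\delta\ll\eps\ll\sigma\ll\zeta\ll\rho\ll\mu,
\]
and write $M=M(\mu)$. Choose $\mu_1\ll\eta$ and then $\mu_2\ll1/M(\mu_1)$. There are three cases.
\begin{itemize}
\item[(L1)] At least $2\mu_2n^2$ vertices are adjacent to a leaf. We take $\mu=\mu_2$.
\item[(L2)] (L1) fails, and at least $\lambda n^2/2$ flexible edges contain a leaf. We take $\mu=\mu_1$.
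\item[(P)] Both fail. We take $\mu=\mu_1$.
\end{itemize}
Case~L means (L1) or (L2). In this section, constants implicit in $O(\cdot)$ depend only on $\alpha,\gamma,\lambda$. Those in $O_M(\cdot)$ may depend on all our constants.

We will partition $V$ into \emph{units}, some of which are called \emph{ports}. In Case~L all units are singletons, and all are ports. In Case~P the units have size one or two, and the ports are those of size two. For a port $U$ and $v\notin U$, the \emph{claw} $(U,v)$ consists of the edges between $v$ and $U$. We call it a claw \emph{at} $U$. For a port $U$ and another unit $U'$, the \emph{cell} $(U,U')$ consists of the claws $(U,v)$ with $v\in U'$. Note that $(U,U')$ and $(U',U)$ have the same edges if both are defined.

We will also designate some disjoint \emph{links} in the trees. A \emph{short link} is a leaf in Case~L and a vertex of degree two in Case~P. A \emph{long link} is a pair of adjacent vertices of degree two; long links occur only in Case~P. The \emph{anchors} of a link are its neighbours outside it, and they will never lie in links. A link is \emph{at} the port $U$ if its anchors are embedded onto $U$. So embedding a short link at $U$ uses one claw at $U$.

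\begin{lemma}\label{approx}
There are units, links, a set of edge-disjoint cells called the \emph{pool}, a partial packing, and for each $t$ two disjoint sets $A_t,A'_t\subseteq V$ not used by $T_t$, such that the following hold.
\begin{itemize}
\item[(A1)] Each claw of the pool is completely unused or is used by a short link at its port. Each vertex lies in at most $\eps n$ unused edges outside the pool and in at most $\sqrt\sigma n$ unused edges of the pool.
\item[(A2)] The unembedded vertices consist of some long links at ports, the switches in {\rm(A6)}, and a \emph{remainder} of at most $\eps n$ vertices in each tree. Each component of the remainder has at most $2M$ vertices and at most two neighbours outside it. These neighbours are embedded and do not lie in links at ports. For each $x\in V$, at most $\eps n$ edges join the remainder to vertices embedded at $x$.
\item[(A3)] Let $I\subseteq[s]$, and let $\mathcal U$ and $\mathcal U'$ be disjoint sets of units and of ports respectively, with $|I|\le12$ and $|\mathcal U|+|\mathcal U'|\le12$. Then for at least $\rho n$ ports $U\subseteq\bigcap_{t\in I}A'_t$, the pool contains all cells $(U,U')$ with $U'\in\mathcal U$ and all cells $(U',U)$ with $U'\in\mathcal U'$.
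\item[(A4)] For each port $U$, each $y\notin U$ and each $t$, at least $\rho n$ pool claws $(U,v)$ with $v\in A_t$ are used by trees $T_{t'}$ with $t'\ne t$ and $y\in A_{t'}$.
\item[(A5)] Any $j$ trees have at most $6jk+(j+k)\cdot o(n)$ short links at any $k$ ports.
\item[(A6)] In Case~P, each tree and each port has at most $\sqrt\sigma n$ unembedded long links. For each port $U$ and all $y,y'\notin U$, at least $\rho\sigma n$ of those at $U$ belong to trees $T_t$ with $y,y'\in A'_t$. Each tree has at most one link at each port. Moreover, there are $n-1$ unembedded leaves, called \emph{switches}. The $i$th can be embedded at either $i$ or $i+1$, regardless of the choices for the others, and without using the pool or the sets $A_t,A'_t$.
\item[(A7)] Each marked vertex is a switch or is embedded, and lies in no link. Each vertex of $V$ has received at most $\eta^{-2}-2$ marked vertices.
\end{itemize}
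\end{lemma}

The rest of this section proves Lemma~\ref{approx}. Put $\beta=c/2$.

\subsection{Cutting the trees}
Root each tree. Let $\nu(w)$ be the sum of the degrees of $w$ and of its children. The sum of $\nu$ over a tree is at most $3n$. In $T_t$ choose a closed set $B_t$ of at most $7n^\beta$ \emph{hubs}, containing all marked vertices and all $w$ with $\nu(w)>n^{1-\beta}$. If $e(T_t)\ge2$, we also put two \emph{special} leaves and their neighbours into $B_t$.

Apply Lemma~\ref{cut} to $B_t$ to obtain $W_t$ and $S_t$. In (L2), if $T_t$ has at most $n/(2M)$ vertices adjacent to leaves, we add these to the set to which the lemma is applied. The vertices of $W_t\setminus B_t$ are \emph{joints}, and the components of $T_t-W_t-S_t$ are \emph{pieces}. For $w\in W_t$, let $d'(w)$ be its number of neighbours in $W_t\cup S_t$. The sum of $d'$ over $W_t$ is at most $4\delta n$.

We now choose the links, all inside pieces. In (L1) take $\mu n^2$ leaves with distinct parents, where these parents also lie in pieces. This is possible as $\delta\ll\mu$. In (L2) take $\mu n^2$ leaves whose parents are joints. This is possible since at most $4M\mu_2n$ trees have more than $n/(2M)$ vertices adjacent to leaves, and only $O(n^{1+\beta}n^{1-c})=o(n^2)$ flexible edges join a hub to a leaf.

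In Case~P there are at least $\lambda n^2/2$ non-leaves. At most $2\mu_2n^2$ of them are adjacent to a leaf, and hence at most $2\mu_2n^2$ have three or more non-leaf neighbours. Delete these vertices and all $W_t\cup S_t$. This removes at most $7\delta n^2$ vertices. The other non-leaves have degree two and form at most $7\delta n^2$ downward paths. So they contain $\lambda n^2/20$ disjoint downward paths $x_0\dots x_4$. On $\mu n^2$ of these take $x_2$ as a short link, and on $\sigma n^2$ others take $x_2x_3$ as a long link. Choosing proportionally, we may assume that each tree has at most $\sqrt\mu n$ short links and at most $\sqrt\sigma n$ long links. No anchor is the top of its piece in this case.

The \emph{type} of a piece is its isomorphism class as a rooted tree, with its links and any vertex adjacent to $S_t$ distinguished. There are $O_M(1)$ types. Let $N(w,\tau)$ be the number of pieces of type $\tau$ with parent $w$. If $w$ is a hub and $N(w,\tau)<n^{1-2\beta}$, we \emph{discard} these pieces and reset $N(w,\tau)$ to $0$. This discards $o(n)$ vertices of each tree. From now on, `piece' means a piece which was not discarded. A \emph{hub edge} joins a hub to the top of a piece.

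\subsection{Embedding the hubs and joints}
Give a hub $w$ the \emph{weight} $\sum_\tau N(w,\tau)/n$, and let $\bar\ell n^2$ be the number of hub edges. Only $o(n^2)$ flexible hub edges end in a leaf, and each other hub edge lies directly above an edge which is not a hub edge. Hence $\bar\ell\le1/2-\lambda/3$.

Split $V$ into $n^{3/4}$ \emph{blocks}, each of size $b$ or $b-1$, where $b\approx n^{1/4}$.

\begin{claim}\label{hubs}
We can assign each tree to a block, with at most $4b$ trees per block, and pack the forests $T_t[B_t]$ into their blocks so that the following hold. Let $\ell(x)$ be the total weight of the hubs at $x$.
\begin{itemize}
\item[(i)] For some $a\ge0$ we have $a\le\ell\le1-\lambda/4$, and $\ell(x)\le\max\{1/2,2a\}+\gamma$ for all but $O(1)$ vertices $x$ of each block.
\item[(ii)] Each $x$ receives $O(n^\beta)$ hubs, of which $O(1/\eta)$ are marked. Their values of $\nu$ sum to $O(n)$, and their values of $d'$ sum to $O(\delta n)$.
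\end{itemize}
\end{claim}
\begin{proof}
Call a hub large if its weight is at least $\gamma$, and round the weights of large hubs up to multiples of $\gamma^3$. Two trees are alike if their large hubs induce isomorphic weighted forests and their original total weights round up to the same multiple of $\gamma^3$. There are $O(1)$ classes. From each class give every block the same number of \emph{basic} trees and at most one further tree. Each block now has total weight at most $(\bar\ell+\gamma^2)b$.

A vertex is admissible for a hub if embedding the hub there preserves the partial packing. In a set of $b$ vertices, embed the large hubs of one block's basic trees in order of decreasing weight, each at an admissible vertex of least current load. While all loads are at most $1$, each vertex holds $O(1)$ large hubs. So each large hub has $O(1)$ inadmissible vertices, and each vertex is inadmissible for $O(1)$ large hubs. Thus each hub is put on a load of at most $\bar\ell+2\gamma^2$, and all loads stay below $1-\lambda/4$.

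Let $y$ be a vertex of least final load $a'$. If $y$ was admissible for a hub, then this hub was put on a load of at most $a'$. That load was either zero or at least the weight of the hub. So all but $O(1)$ final loads are at most $\max\{1/2+\gamma,2a'\}$.

Copy this placement to all blocks, deleting one vertex for each smaller block. In each block $O(1)$ large hubs remain, and we embed them by the same rule. Now (i) holds for the original weights with $a=(1-\gamma^2)a'$.

Define the cost of $w\in B_t$ to be $1/|B_t|+\nu(w)/(3n)+d'(w)/(4\delta n)$, plus $\eta$ if $w$ is marked. Each tree has total cost at most $4$, and so far each vertex has cost at most $4/\gamma$. Embed the other hubs one at a time, at admissible vertices of load at most $\bar\ell+\gamma$ and cost at most $100/\gamma$. At least $\gamma b/2$ vertices of the block satisfy these two bounds, and only $O(n^{3\beta})$ are inadmissible. These steps create no load above $1/2$, so (i) persists. The bound on costs gives (ii).
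\end{proof}

In Case~P we next choose the switches. For $i=1,\dots,n-1$, take a new special leaf whose tree has not used or reserved $i$ or $i+1$, and such that the edges from the image of its neighbour to $i$ and $i+1$ are not used or reserved. Unembed it, and reserve these two edges and, for its tree, these two vertices. There are at least $3n/2$ special leaves and the conditions exclude only $O(n^{3\beta})$, so this is possible. For the rest of the construction, reserved edges and vertices count as used.

Let $nf(x)$ be the number of edges inside pieces whose parent is a hub at $x$, so that $f\le M$. Fix a vertex $x_0$ of least load, and increase $f(x_0)$ until $\av\ell+\av f=1/2$. Apply Lemma~\ref{plan}, and write $\pi=\pi_{x_0}$ and $K=K_{x_0}$. For a piece $P$ let $(\pi_P,K_P)=(\pi_x,K_x)$ if its parent is a hub at $x$, and $(\pi_P,K_P)=(\pi,K)$ if its parent is a joint. Let $e_P$ count the edges inside $P$, together with the edge to its parent if that is a joint. Put $h(uv)=\ell(u)\pi_u(v)+\ell(v)\pi_v(u)$. All but $O(\delta n^2)$ tree edges are hub edges or are counted by some $e_P$. So unless $u,v\in V^+$, (F2) gives
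\begin{equation}\label{one}
h(uv)+\frac2{n^2}\sum_Pe_PK_P(u,v)=1+O(\delta)\qquad\text{and}\qquad h(uv)\le1-\alpha\lambda/2.
\end{equation}

\begin{claim}\label{joints}
The partial packing $\phi$ can be extended to all joints, each outside the block of its tree, so that the following hold for all $x,y\in V$.
\begin{itemize}
\item[(J1)] Over the hubs and joints $w$ at $x$, we have $\sum(1+d'(w))=O(\delta n)$ and $\sum\nu(w)=O(n)$.
\item[(J2)] For any blocks $X,Y$, at most $2n^{1-\beta/2}$ pieces of trees assigned to $X$ have as parent a joint embedded in $Y$.
\item[(J3)] For each tree and each type $\tau$, summing over the joints $w$ of the tree,
\[
\sum_wN(w,\tau)\frac{K(\phi(w),y)}{\pi(\phi(w))}=(1+O(\delta))\pi(y)\sum_wN(w,\tau)+o(n).
\]
\item[(J4)] Fix a set of types, and suppose that $N$ pieces of these types have a joint as parent. The number of these whose parent is at $x$ lies between $\pi(x)N/n-O(\delta n)$ and $(1+O(\delta))\pi(x)N/n+o(n)$.
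\item[(J5)] In {\rm(L2)}, property {\rm(A5)} holds, and for $x\ne y$ only $O(\delta n)$ links at $\{x\}$ belong to trees which use $y$.
\end{itemize}
\end{claim}
\begin{proof}
Embed the joints tree by tree, from the root downwards. Put each at an admissible vertex $x$ outside the block of its tree, with probability proportional to $\pi(x)$. Stop if (J1) fails, with a large implied constant. Until then each vertex lies in $O(\delta n)$ used edges. As $B_t$ is closed, only $O(\delta n)$ vertices are excluded at each step. Each other vertex $x$ is chosen with probability $(1+O(\delta))\pi(x)/n\le3/n$.

Every joint has $\nu(w)\le n^{1-\beta}$. So Lemma~\ref{chernoff} with $\xi=\delta$ and $a=n^{1-\beta/2}$, together with Claim~\ref{hubs}(ii), shows that with high probability the process does not stop, and that (J1)--(J3) and the upper bound in (J4) hold.

For the lower bound in (J4), it suffices to show that the joints for which $x$ was excluded have total degree $O(\delta n^2)$. Only $O(\delta n)$ trees use $x$ or are assigned to its block. Any other such joint has an earlier neighbour at one of the $O(\delta n)$ vertices $x'$ for which $xx'$ is used. For each $x'$, the joints with a parent at $x'$ have total degree $O(n)$ by (J1). Those with a hub child at $x'$ have total degree $O(n^\beta)\cdot n^{1-\beta}$.

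For (J5), fix $j$ trees and $k$ vertices. The conditional expectations of the numbers of their links at these vertices sum to at most $3jk$. Apply Lemma~\ref{chernoff} with $\xi=1$ and $a=(j+k)n^{1-\beta/2}$, and take a union bound. For the last assertion, expose one tree at a time. A tree contributes at most $n^{1-\beta}$. Its conditional expectation is at most $n\cdot\delta n\cdot(3/n)^2$, except for the $O(n^\beta)$ trees with a hub at $y$, where it is at most $3$. So Lemma~\ref{chernoff} applies again.
\end{proof}

Property (A7) follows from Claim~\ref{hubs}(ii). In (L1) and (P) a tree can have at most one link at a port, so (A5) holds in all cases.

\subsection{Placing the pieces fractionally}
In Case~P, form the ports by pairing vertices outside $V^+$ which lie in the same block and whose loads differ by at most $b^{-1/2}$. Only $o(n)$ vertices remain unpaired. We write $u^*$ for the partner of $u$.

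Let $G$ be obtained from $K_n$ by deleting all used edges, all edges inside blocks and all edges inside $V^+$. If an edge between two units is deleted, we delete all edges between them. Let $V_t$ be the union of the units which lie outside the block of $T_t$ and contain no vertex used by $T_t$. By (J1), each vertex misses $O(\delta n)$ edges and lies outside $O(\delta n)$ of the sets $V_t$. Also $|V\setminus V_t|=O(\delta n)$. So by (F1) and Lemma~\ref{correct}, for each piece $P$ of $T_t$ there is a symmetric function $\tilde K_P$, supported on the edges of $G[V_t]$ and equal to $K_P+O(\delta)$ there, such that
\begin{equation}\label{rows}
\sum_v\tilde K_P(u,v)=n\pi_P(u)\qquad\text{for all }u\in V_t.
\end{equation}
We need this exact identity because $\delta$ is not small compared with $1/M$.

We define a \emph{mass} on \emph{placements} of $P$ as follows. Let $x$ be the image of the parent of $P$. The top goes to $y\in V_t\cap N_G(x)$ with mass $\pi_P(y)/n$ if the parent is a hub, and with mass $K(x,y)/(n\pi(x))$ if it is a joint. The total mass is $1+O(\delta)$. We then proceed downwards: each child of a vertex at $u$ goes independently to $v$ with probability $\tilde K_P(u,v)/(n\pi_P(u))$.

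In Case~L all links are \emph{active}. In Case~P a link becomes active if both its anchors land on paired vertices. In this event we immediately move its lower anchor to $u^*$, where $u$ is the image of the upper anchor, and continue from there. The two vertices of an active long link are omitted from the placement. The edges of a placement are therefore a possible hub edge, the claws of active short links, and other edges, which we call \emph{ordinary}.

Let $Q(u,v)$ be the sum of $K_P(u,v)/n^2$ over all short links, where $P$ is the piece containing the link. Define $Q'$ likewise for long links. For a cell $(U,U')$ inside $G$, evaluate $Q$ and $Q'$ at some $u\in U$ and $v\in U'$, and put
\[
p(U,U')=\begin{cases}Q&\text{in Case L},\\ 2Q+3Q'&\text{in Case P, if $U'$ is a port},\\ 2Q+4Q'&\text{in Case P, otherwise.}\end{cases}
\]
By (F3), the choice of $u,v$ matters only up to $o(1)$. We have $\alpha\mu/2\le p(U,U')=O(\mu)$. Let $p(uv)$ be the sum of $p$ over the cells containing the edge $uv$.

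\begin{claim}\label{loads}
Summing masses over all pieces, and counting edges and links with multiplicity, we have the following.
\begin{itemize}
\item[(i)] The pieces of one tree use a given vertex with mass at most $1-\alpha/3$. In Case~P, they have an active link at a given port with mass at most $\eta$.
\item[(ii)] An edge $uv$ of $G$ is used as an ordinary edge with mass at most $1-h(uv)-p(uv)+O(\delta)$. Each claw of a cell $(U,U')$ is used with mass at most $(1+O(\delta))p(U,U')$.
\item[(iii)] At each $x$, the hub edges and ordinary edges have total mass at least $n-\sum_vp(xv)-O(\delta n)$. The edges in claws have mass at least $\sum_vp(xv)-O(\sigma n)$.
\item[(iv)] At each port, the active short links have mass at least $\alpha\mu n/2$. In Case~P, the active long links have mass between $\alpha\sigma n/2$ and $O(\sigma n)$.
\end{itemize}
\end{claim}
\begin{proof}
Consider a group of $N$ pieces of $T_t$. This is either a single piece whose parent is a hub, or all pieces of one type whose parents are joints. Their tops go to $y$ with total mass at most $N'\pi_P(y)/n$. Here $N'=1$ in the first case, and $N'=(1+O(\delta))N+o(n)$ in the second case by (J3). By symmetry and~\eqref{rows}, the transitions preserve the measure $\pi_P$ on $V_t$. So the same bound holds for every vertex of the piece, and each edge inside the piece goes to the ordered pair $(u,v)$ with mass at most $N'\tilde K_P(u,v)/n^2$. Moving an anchor changes the bounds below it by a factor $1+o(1)$, by (F3) and since only $o(n)$ vertices are unpaired. By (J4), the edges from joints to tops obey the corresponding bound in aggregate. Now (i) follows from $(1/2+\eta)(2-\alpha)\le1-2\alpha/5$ and $\mu\ll\eta$.

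For (ii), we compare with the sum in~\eqref{one}. In Case~L the links contribute $2Q=p(uv)$ to it, and each of the two claws on $uv$ receives half. In Case~P the links contribute $4Q+6Q'$. If $u$ and $v$ are both paired, then all but $o(1)$ of this comes from active links. If only $u$ is paired, the same is true of the part $2Q+4Q'$ in which $v$ is the image of a link vertex and not of an anchor. If neither is paired, then $p(uv)=0$. This proves the first assertion. In Case~P the claw $(U,v)$ is used when the upper anchor is at either vertex of $U$, so its mass is at most $(1+O(\delta))2Q$.

For (iii), sum~\eqref{one} over all edges at $x$. This expresses $n+O(\delta n)$ as $n\ell(x)$, for the upper ends of the hub edges, plus $\pi_P(x)/n$ for every other end of an edge inside or directly above a piece $P$. We claim that the actual masses fall short of these amounts by $O(\delta n)$ in total.

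For ends which are hubs this is clear, and for joints it follows from (J4). For the other ends we may ignore the $O(\delta n)$ trees with $x\notin V_t$, since each accounts for $O(1)$. Tops have the right mass by definition or by (J3), except for those whose parent lies at one of the $O(\delta n)$ non-neighbours of $x$ in $G$. By (J1) these tops have total degree $O(\delta n^2)$, which causes a loss of $O(\delta n)$. Finally, within a group, the distribution of any vertex falls short of $N'\pi_P/n$ by a total of $O(\delta N)+(N'-N)(1+o(1))$. All transition probabilities are $O(1/n)$. So for a child, the shortfall at the single vertex $x$ is $O(1/n)$ times this amount. A moved anchor inherits the bound from its upper anchor, which is not a top. This proves the claim.

As in (ii), the ends of edges of active links account for $\sum_vp(xv)+O(\delta n)$, of which $O(\sigma n)$ comes from long links. So (iii) holds. The same estimate for the anchors gives (iv), since $\pi_P\ge\alpha$ and $\delta\ll\sigma$.
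\end{proof}

Call a placement \emph{proper} if its vertices and its parent lie in distinct blocks, except that the two anchors of an active link share a block. Improper placements have mass $o(1)$ for each piece, and contribute $o(n)$ to (iii) and (iv). We keep only the proper placements.

\subsection{Rounding}
A \emph{slot} is a pair $(t,y)$ with $y\in V_t$. We make random choices in two stages.

In the first stage, independently for each pair of units, we put at most one cell between them into the pool, choosing $(U,U')$ with probability $p(U,U')$. Independently, for each $t$ and each unit containing no vertex used by $T_t$, we put this unit into $A_t$, $A'_t$ or $A''_t$ with probability $\eta$ each. Otherwise its slots are \emph{open}. By Chernoff's bound, with high probability (A3) holds and each $x$ lies in $\sum_vp(xv)+o(n)$ pool edges.

In the second stage, consider the following bipartite multigraph between the edges of $G$ outside the pool and the open slots. For each hub $w$ of $T_t$ embedded at $x$ and each type $\tau$, join $xy$ to $(t,y)$ by an edge with label $(w,\tau)$ and weight
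\[
\frac{N(w,\tau)\pi_x(y)}{n(1-p(xy))(1-3\eta)}.
\]
By~\eqref{one} and Claim~\ref{loads}(i), the weights at each vertex sum to at most $1-\alpha^2$. We associate an edge of $G$ with the blocks of its ends, and $(t,y)$ with the blocks of $T_t$ and $y$. The multigraph then splits according to pairs of blocks. The bipartite matching polytope is integral. So for each pair of blocks, independently, we can choose a random matching which contains each edge with probability equal to its weight. Over both stages, the outcomes for different pairs of blocks are independent.

A proper placement of a piece of $T_t$, with parent $w$ and type $\tau$, has the following \emph{resources} and \emph{requirements}.
\begin{itemize}
\item If $w$ is a hub, the slot of the top must be matched with label $(w,\tau)$.
\item In Case~P, for each active link at a port $U$, the pair $(t,U)$ is a single resource, and we require $U\subseteq A''_t$.
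\item The slot of every other vertex must be open and unmatched.
\item Each ordinary edge must lie outside the pool and be unmatched.
\item The claw of each active short link must lie in the pool.
\end{itemize}
These resources belong to distinct pairs of blocks, so the requirements are independent. The first has probability $N(w,\tau)\pi_x(y)/n\ge\alpha n^{-2\beta}$. Each of the others has probability at least $\alpha\mu/2$. By Claim~\ref{loads}(i) and (ii), the total mass of the placements with a given requirement is at most $1+O(\delta)$ times its probability.

Define a hypergraph $H$ with one edge for each proper placement whose requirements all hold. The edge consists of the piece and the resources. Its weight $\omega$ is $1-\sqrt\delta$ times the mass, divided by the probability that all requirements hold. A matching in $H$ extends our partial packing. Indeed, each hub edge is matched to the slot of its top, so it cannot be used in any other way.

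\begin{claim}\label{conc}
With high probability, $H$ has weighted degrees at most $1$ and weighted codegrees at most $n^{-\beta/3}$. Moreover, let $g$ be a function on placements with values $O_M(1)$, which is supported on the pieces of one tree or on the placements with a vertex or parent at one given $x\in V$. Then, with probability $1-n^{-\omega(1)}$, the sum $\sum_e\omega(e)g(e)$ is within $o(n)$ of its expectation.
\end{claim}
\begin{proof}
Prescribing the images, in distinct blocks, of $j$ vertices of a piece leaves mass $O_M(n^{-j})$. There are at most $n$ pieces in each tree and at most $n^2$ in all, and $O(n)$ pieces have their parent at any given vertex.

Consider the placements containing a given piece or resource, and let $\Pi$ be a pair of blocks other than that of this resource. To have a resource in $\Pi$, a placement must put a further vertex of the piece, or its tree, or its parent, into a block of $\Pi$. By the bounds above, such placements have total mass $O_M(b/n)$, with one exception. The exception arises when the parent is a joint, the blocks of both the tree and the parent are prescribed, and only one vertex of the piece is prescribed. Here (J2) gives mass $O_M(n^{-\beta/2})$.

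Weights exceed masses by a factor $O_M(n^{2\beta})$ if the parent is a hub, and $O_M(1)$ otherwise. The codegree bound follows. For the degree of a resource, condition on the outcome in its own pair of blocks. The expected degree of any piece or resource is then at most $(1-\sqrt\delta)(1+O(\delta))\le 1-\delta$. Apply Lemma~\ref{mcd} to the outcomes in the other pairs, separately for the two kinds of parent. Each placement involves $O_M(1)$ pairs. So $\sum c_i^2\le\max c_i\sum c_i$ is $O_M(n^{4\beta}b/n)$ and $O_M(n^{-\beta/2})$ respectively, and the degree bound follows. The same estimates apply to $n^{-1}\sum_e\omega(e)g(e)$.
\end{proof}

We use the following functions $g$. For each $x$, we count the hub edges and ordinary edges at $x$, the claw edges at $x$, the pieces with parent at $x$, and the vertices at $x$ which are adjacent to $S_t$. The last of these has mass $O(\delta n)$. For each tree we count the vertices of the pieces which are placed, and for each port we count the active long links. The expectation of each sum is $1-\sqrt\delta$ times the corresponding mass.

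We also count the links described in (A4). This function depends on the events $y\in A_{t'}$ and $v\in A_t$. The proof of Claim~\ref{conc} still applies, since the block pairs of these two events again prescribe the block of the tree or of a further vertex.

To bound the expectation, start from Claim~\ref{loads}(iv). Omit $T_t$, the trees which already use a vertex in the unit of $y$, and the placements which meet this unit. By (J1) and (J5), mass at least $\alpha\mu n/4$ remains. The two events have probability $\eta^2$, and conditioning on them affects at most two requirements. Each of these keeps at least an $\alpha^2$ proportion of its probability, because the second stage leaves any vertex unmatched with probability at least $\alpha^2$. So the expectation is at least $\alpha^5\eta^2\mu n/5\ge2\rho n$. In the same way, the count of long links in (A6) has expectation at least $2\rho\sigma n$.

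Fix an outcome for which all these estimates hold, apply Corollary~\ref{nibble}, and embed the pieces accordingly. The remainder consists of the sets $S_t$, the discarded pieces and the pieces missed by the matching. Property (A1) follows from Claim~\ref{loads}(iii). Property (A2) follows from Lemma~\ref{cut}, Claim~\ref{hubs}(ii), (J1) and the fact that each piece has mass $1+O(\delta)$. We have just verified (A4) and (A6). This proves Lemma~\ref{approx}. \qed

\section{Completing the packing}\label{sec:complete}

\begin{proof}[Proof of Theorem~\ref{flex}]
Apply Lemma~\ref{approx}. Since $\sum_te(T_t)=\binom n2$, the number of unused edges always equals the number of tree edges still to be embedded.

\step{Step 1: Creating a reserve.}
Put each cell of the pool into the \emph{reserve} independently with probability $\zeta$, and unembed the short links which use these cells. Call these links, and the long links in (A2), \emph{waiting}. Let $\kappa=\zeta^{13}$. By Chernoff's bound we may assume that each vertex lies in at most $2\zeta n$ unused edges, that each tree has at most $2\zeta n$ waiting short links, and that (A3) holds for the reserve with $2\kappa$ in place of $\rho$. By (A1), at each port the numbers of unused pool claws and of waiting short links differ by at most $\sqrt\sigma n$.

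Steps 2 and 3 will use at most $\sigma^{1/5}n$ edges at each vertex and at most $\sigma^{1/5}n$ vertices of each $A'_t$. So the following holds throughout.
\begin{itemize}
\item[(R)] Property (A3) holds with $\kappa$ in place of $\rho$, for the completely unused cells of the reserve and the unused parts of the sets $A'_t$.
\end{itemize}

\step{Step 2: The remainder.}
By (A2), (R) and Lemma~\ref{greedy}, we can embed the remainder of each $T_t$ into $A'_t$. This uses only reserve edges, and at most $\eps^{1/3}n$ at each vertex. In Case~L, orient each unused edge outside the pool arbitrarily, regard it as a claw at its tail, and go to Step~4.

\step{Step 3: The long links.}
Suppose that we are in Case~P. For a paired vertex $v$ let $k(v)$ be the number of waiting links at its port, and otherwise let $k(v)=0$. Embed the switches so that each $v$ lies in a number of unused edges congruent to $k(v)$ modulo $2$. To do so, note that changing the $i$th switch changes only the parities at $i$ and $i+1$. So we can correct $1,\dots,n-1$ in turn, and then $n$ is correct as $\sum_vk(v)$ is even.

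Let $\mathcal C$ be the set of completely unused pool claws. Remove at most one claw at each port from $\mathcal C$, so that the number of claws at each port has the same parity as the number of waiting links there. By (R) we can do this so that each vertex lies in a bounded number of the removed claws. We treat their cells as used for the purposes of (R). Let $L$ be the graph of unused edges outside $\mathcal C$. Then all degrees of $L$ are even and at most $\eps^{1/4}n$. If $N_2$ short links and $N_3$ long links are waiting, then
\begin{equation}\label{mod}
e(L)=3N_3+2(N_2-|\mathcal C|)\equiv N_3\pmod4.
\end{equation}

Decompose $L$ into cycles, and triangulate each cycle abstractly in a zigzag, so that each of its vertices lies in at most two chords. For each chord $xy$, use (R) to choose a port $\{u,u^*\}$ whose claws to $x$ and $y$ lie in $\mathcal C$, and remove these claws from $\mathcal C$. Replace the chord by $xuy$ in one of its two triangles and by $xu^*y$ in the other. We choose the port disjoint from these triangles and from the ports of their other chords. We also avoid the at most $\eps^{1/8}n$ ports which have been chosen $\eps^{1/8}n$ times. The result is a family of edge-disjoint cycles of length at most $6$, covering $L$ and the removed claws. Each vertex lies in at most $\eps^{1/9}n$ of them, and their total length is congruent to $e(L)$ modulo $4$.

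Given a cycle $x_1\dots x_j$ and a port $U=\{u,u^*\}$, we can embed $j$ long links at $U$ along the paths $ux_ix_{i+1}u^*$, with indices modulo $j$. This uses exactly the edges of the cycle and of the $j$ claws $(U,x_i)$. We say that we \emph{cover the cycle from $U$}.

Cover each of our short cycles from a port given by (R) which has been chosen fewer than $\eps^{1/18}n$ times for this purpose. For each edge $x_ix_{i+1}$ we need a waiting long link at this port whose tree $T_t$ has $x_i$ and $x_{i+1}$ unused in $A'_t$. By (A6) there were at least $\rho\sigma n$ such links, from distinct trees, and fewer than $\eps^{1/20}n$ have become unsuitable.

Let $r_U$ be the number of long links still waiting at $U$. Write $r_U=3j_U+4k_U$ with $1\le j_U\le4$, and split these links into $j_U$ triples and $k_U$ quadruples. By~\eqref{mod}, $\sum r_U$ is divisible by $4$, and hence so is $\sum j_U$. So we can arrange the triples into groups of four with distinct ports.

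For each group, use (R) to choose three new ports in turn. We require that they are joined to each other by unused reserve cells, that they receive unused reserve cells from the four ports of the group, and that they lie in the unused part of $A'_t$ for all twelve links. They span a copy of $K_{2,2,2}$, which decomposes into four triangles. Cover one triangle from each port of the group. For each quadruple choose two ports in the same way, and cover the $4$-cycle between them. We avoid ports which have been chosen $\sigma^{1/4}n$ times, so the bounds promised in Step~1 hold.

Now all long links are embedded, and the unused edges are exactly those of the claws left in $\mathcal C$. At each port we have used one claw per long link, and an even number of further claws. So at each port, the numbers of remaining claws and of waiting short links have the same parity.

\step{Step 4: Balancing.}
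In both cases, the unused edges are now partitioned into claws and only short links are waiting. Let $g(U)$ be the number of claws at $U$ minus the number of waiting links at $U$. Then $\sum g(U)=0$, $|g(U)|\le5\sigma^{1/5}n$, and $|U|$ divides $g(U)$. Replacing a cell $(U,U')$ between two ports by $(U',U)$ moves $|U|$ claws from $U$ to $U'$. So by (R) and Lemma~\ref{flow} we may assume that $g=0$.

\step{Step 5: Exchanges.}
At each port $U$, pair the waiting links with the unused claws arbitrarily. Call these pairs \emph{demands}. Consider a demand consisting of a link of $T_t$ and a claw $(U,y)$. An \emph{option} for it is an embedded short link of another tree $T_{t'}$ which uses a pool claw $(U,v)$, where $v\in A_t$ and $y\in A_{t'}$. To take the option is to move this link from $v$ to $y$ and to embed the waiting link at $v$. The option \emph{consumes} the moved link and the pairs $(t,v)$ and $(t',y)$. No vertex of $A_t$ has yet been used by $T_t$. So it suffices to choose an option for each demand in such a way that nothing is consumed twice.

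We apply Theorem~\ref{haxell}. Consider $d\ge1$ demands and a set $R$ of at most $5d$ links and pairs. By (A4) these demands have at least $\rho nd/2$ options in total. A link in $R$ is consumed by at most $2\zeta n$ options, namely at most one for each demand at its port. A pair in $R$ is consumed in the role of $(t,v)$ by at most $2\zeta n$ options, namely at most one for each demand of $T_t$.

For the role of $(t',y)$, fix $y$. Suppose that $k_y$ of our demands have a claw $(U,y)$ and that $R$ contains $j_y$ pairs $(t',y)$. These demands have distinct ports, and $k_y\le2\zeta n$. By (A5), the number of options which consume a pair of $R$ in this role is at most
\[
\sum_y\big(6j_yk_y+(j_y+k_y)o(n)\big)\le61\zeta nd.
\]
Since $\zeta\ll\rho$, some option consumes nothing in $R$. So Theorem~\ref{haxell} completes the decomposition. The assertion about marked vertices follows from (A7), as each vertex receives at most two switches.
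\end{proof}

\section{Packing trees which consist mostly of large stars}\label{sec:stiff}

Call a family of trees \emph{normalised} if it has $\binom n2$ edges in total, each tree has at most $(n-1)/2$ edges, and any two together have more than $(n-1)/2$ edges. We split such a family into $n$ \emph{bundles}: take the trees in order of decreasing size, and add each to a bundle with the fewest edges so far.

\begin{lemma}\label{bundles}
Each bundle consists of one or two trees, and the first has at least $n/5$ edges. The sizes of any two bundles differ by a factor of at most two. If $j$ bundles have at least $0.9n$ edges, then every bundle has at most $n-1-0.8j$ edges.
\end{lemma}
\begin{proof}
The average size of a bundle is $r=(n-1)/2$. So a bundle with two trees never receives a third. There are at least $n$ trees, and if there are exactly $n$, then all have $r$ edges. Otherwise every first tree has more than $r/2$ edges, as at most one tree is smaller. Let $a$ be the least final size of a bundle, so that $a>r/2$. A second tree is added to a bundle of size at most $a$ and is no larger than the first tree. So all sizes are at most $2a$. Finally, $a(n-j)+0.9nj\le rn$ gives $a\le r-0.4j$.
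\end{proof}

The aim of this section is the following result.

\begin{thm}\label{stiff}
Suppose $1/n\ll c,\lambda\ll\theta\le1/20$. Consider a normalised family with at most $\lambda^2n^2$ edges which are $n$-flexible, and with at most $\lambda n$ bundles which have at least $(1-2\theta)n$ edges. Then the family decomposes $K_n$.
\end{thm}

The terms `block' and `hub' are defined afresh in this section.

\subsection{Profiles and cyclic blocks}

\begin{lemma}\label{profile}
Suppose $1/N\ll c\ll\delta\le1$. There is a set of at most $N^{1/10}$ integer sequences, called \emph{profiles}, with the following property. Let $A$ be a multiset of integers, each at least $N^{1-c}$, with sum at most $3N$. Then there are a profile $(d_1,\dots,d_h)$ and distinct members $a_1,\dots,a_h$ of $A$ such that $N^{1-c}\le d_i\le a_i\le(1+\delta)d_i$ and $\sum d_i\ge\sum A-\delta N/2$.
\end{lemma}
\begin{proof}
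Round each member down to the form $\lceil N^{1-c}(1+\delta/20)^j\rceil$. There are at most $J=100c\log N/\delta$ relevant values of $j$. For each $j$, round the sum of the members with this value down to a multiple $i_j$ of $\delta N/(4J)$. Keep the least number of these members whose sum reaches this multiple. The total loss is at most $\delta N/2$. The result depends only on $(i_j)$, and $\sum i_j\le12J/\delta$. So there are at most $2^{13J/\delta}\le N^{1/10}$ possible results.
\end{proof}

Let $b\approx\sqrt N$ be odd, and identify a set $X$ of $b$ host vertices with $\mathbb Z_b$. Suppose that for each $x\in X$ we have a forest $F_x$ with \emph{hubs} $w_1,\dots,w_h$, where $w_i$ is adjacent to at least $d_i$ leaves, for a common profile $(d_i)$. Since $h\le3N^c$, we can greedily choose integers $0=s_1<\dots<s_h<b/2$ with distinct differences. Embed the hub $w_i$ of $F_x$ at $x+s_i$. Edges between hubs receive distinct images, because the image determines the two indices and then $x$. Cover every other edge $\{x-j,x\}$ with $0<j<b/2$ by embedding a leaf of the hub $w_1$ of $F_x$ at $x-j$.

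We call the result a \emph{cyclic block}. It uses all edges inside $X$, and each vertex of $X$ receives exactly one hub of each index. To \emph{assign} a vertex $y\notin X$ to the index $i$ is to embed a leaf of $w_i$ at $y$, in every $F_x$ for which the edge from $x+s_i$ to $y$ is unused. After this, all edges between $X$ and $y$ are used.

\subsection{Covering a small clique}
Given $\delta$, call a vertex of a tree \emph{large} if its degree is at least $\delta n$.

\begin{lemma}\label{cover}
Suppose $1/n\ll c,\lambda\ll\delta\ll1$. Let $Z_0\subseteq V$ with $|Z_0|\le3\lambda n$, and for each $z\in Z_0$ let $T_z$ be a tree with between $n/5$ and $n/2$ edges. There is a partial packing of these trees into $Z_0$ which uses all edges inside $Z_0$ and has the following properties.
\begin{itemize}
\item[(C1)] If $T_z$ has a large vertex, then a vertex of maximum degree is embedded at $z$, and no other large vertex of $T_z$ is embedded.
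\item[(C2)] Consider the edges which join an embedded vertex that is not large to an unembedded vertex. There are at most $\sqrt\delta n$ of these in each tree, and at most $\sqrt\delta n$ at each vertex of $Z_0$.
\item[(C3)] Each tree is of one of two kinds. Either it has no large vertex, and its embedded part is connected or empty. Or its embedded part consists of at most $3n^c$ \emph{terminals}, including any embedded large vertex, and of neighbours of terminals which lie on no path between two vertices that are terminals or large. Each vertex of $Z_0$ receives at most $4n^c$ terminals.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\eta$ be a small constant given by Theorem~\ref{flex} for $1/5$ in place of $\lambda$. We may assume that $\delta\ll\eta$. We maintain a set $Z'\subseteq Z_0$ such that the unused edges are those inside $Z'$, and the trees $T_z$ with $z\in Z'$ are untouched. Write $k=|Z'|$. Starting with $Z'=Z_0$, we repeatedly apply the first possible rule below to these trees.

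\emph{Rule 1.} Suppose that some $T_z$ has a large vertex. Embed a vertex of maximum degree at $z$, as a terminal. On $Z'\setminus\{z\}$ embed $k-1$ of its neighbours which have degree at most $4/\delta$ and do not lie on paths to other large vertices. There are at least $\delta n/2$ such neighbours. Remove $z$ from $Z'$.

\emph{Rule 2.} If some $T_z$ has a vertex adjacent to at least $k$ leaves, do the same with this vertex and its leaves.

\emph{Rule 3.} Suppose that $k\le\log n$. Each tree has at least $n/(6\log n)$ non-leaves, and hence a matching of half this size. Discard the edges of this matching which meet a vertex of degree above $\sqrt n$. Half of the rest form an induced matching. As $K_k$ is a union of $k$ matchings, we can cover $Z'$ by such edges. We declare their ends to be terminals, and stop.

\emph{Rule 4.} Suppose that for at least $k^{2/3}$ trees, at least a $1/100$ proportion of the edges are $k$-stiff. In such a tree, at least half of the $k$-stiff edges lie at vertices whose degree is at most $400$ times their number of leaves. Each of these vertices has fewer than $k$ leaves. So we can choose some of them which have between $2k$ and $3k$ leaves in total. By Lemma~\ref{profile} with $N=k$, about $\sqrt k$ of the trees $T_z$ share a profile. Form a cyclic block on the corresponding vertices $z$, with the hubs as terminals. Assign all other vertices of $Z'$ to indices, which is possible as $\sum d_i\ge3k/2$. Remove the block from $Z'$.

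\emph{Rule 5.} Otherwise we finish with Theorem~\ref{flex}. A rooted tree with at least $x$ edges has a subtree with between $x/2$ and $x$ edges which consists of a vertex and some of its child subtrees. To see this, take a lowest vertex with at least $x/2$ edges below it, and add its child subtrees one at a time.

From a tree $T_z$ with $e$ edges we can therefore cut successively $q\ge e/(2k)-1$ subtrees, each with between $k$ and $2k$ edges. A boundary vertex of a subtree is one with a neighbour outside it. The subtrees have at most $2q$ boundary vertices in total, counted with multiplicity. So at least $3q/4$ of them have at most $8$ boundary vertices, and we choose one of these. For all but $k^{2/3}$ trees, at most $e/(10k)\le q/4$ subtrees contain more than $k/10$ of the $k$-stiff edges, and we avoid such subtrees.

By at most $\log_2(8/\eta)$ further cuts, each of which at least halves the excess over $\lceil k/2\rceil$, reduce the chosen subtree to between $k/2$ and $(1/2+\eta)k$ edges. Mark its boundary vertices, of which there are at most $\eta^{-1}$. Only marked vertices have become new leaves, so only $o(k)$ edges have become $k$-stiff. Now drop some of the $k$ subtrees, and prune one more, so that exactly $\binom k2$ edges remain. At least $k^2/5$ of these are $k$-flexible. So Theorem~\ref{flex} covers $Z'$, and we stop.

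Properties (C1) and (C3) are clear. For (C2), consider a tree or a vertex of $Z_0$. Rules 1--4 contribute at most $4|Z_0|/\delta$, $\delta n$, $\sqrt n\log n$ and $2000|Z_0|$ edges respectively. Rule~5 contributes at most $(\eta^{-2}+1)\delta n$.
\end{proof}

\subsection{Proof of Theorem~\ref{stiff}}
Choose constants with $c,\lambda\ll\delta\ll\xi\ll\mu\ll\theta$. Index the bundles as $F_x$ with $x\in V$, and regard them as forests.

\step{Step 1: Blocks.}
All but $2\lambda n$ bundles have at most $\lambda n$ flexible edges and fewer than $(1-2\theta)n$ edges. In such a bundle, consider the vertices with at least $n^{1-c}$ leaves whose degree is at most $1+\delta$ times their number of leaves. These leaves account for all but $3\lambda n/\delta$ edges. Apply Lemma~\ref{profile} with $N=n$, and form as many cyclic blocks $X$ as possible, each from the bundles $F_x$ with $x\in X$. At most $3\lambda n$ vertices lie in no block.

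For a block $X$ with profile $(d_i)$, put $m_X=\sum d_i/n$. Then $m_Xn\le e(F_x)<(m_X+\delta)n$ for $x\in X$, and each hub $w_i$ has degree at most $(1+3\delta)d_i$. In particular, all large vertices of these bundles are hubs.

\step{Step 2: The exceptional set.}
Let $D$ be the set of $x$ for which $F_x$ has two vertices of degree at least $(1/2-\theta)n$. We call these vertices its \emph{centres}, and embed both at $x$. They lie in different trees. Let $Z_0$ consist of the other vertices outside the blocks. For $z\in Z_0$, let $T_z$ be the tree of $F_z$ with a vertex of degree at least $(1/2-\theta)n$ if there is one, and the first tree of $F_z$ otherwise. Apply Lemma~\ref{cover}.

The bundles of $D\cup Z_0$ now have at most $6\lambda n/\delta$ unembedded large vertices, each of degree less than $(1/2-\theta)n$. At least $\theta n/3$ bundles have at most $(1/2+\theta/4)n$ edges. So we can choose a union $P$ of blocks with $m_X\le1/2+\theta/4$, where $7\lambda n/\delta\le|P|\le8\lambda n/\delta$. Embed these large vertices at distinct vertices of $P$, using different blocks for those of the same bundle. This preserves the partial packing.

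Put $Z=D\cup Z_0\cup P$ and $V'=V\setminus Z$. Then $|Z|\le9\lambda n/\delta$. We call the trees of the bundles $F_z$ with $z\in Z$ \emph{exceptional}, and all other trees and their blocks \emph{normal}.

Let $j=|D|$, and take a tournament on $D$ with out-degrees at least $j/2-1$. For each $z\in D$, use leaves of its centres to cover all unused edges from $z$ to its out-neighbours and to $Z\setminus D$. This is possible since no such vertex is used by both trees of $F_z$. By Lemma~\ref{bundles}, the number of unembedded neighbours of the two centres is now at most
\begin{equation}\label{centres}
(n-1-0.8j)-(|Z|-j)-(j/2-1)\le|V'|.
\end{equation}
Finally, for each block in $P$ in turn, assign the vertices of $Z_0$ and of the later blocks in $P$ to indices. Now all edges inside $Z$ are used.

\step{Step 3: Zones.}
For each pair $X,X'$ of normal blocks, independently, choose one of five outcomes. With probability $1/2-\mu-\xi+m_X-m_{X'}$, put $X'$ into the \emph{main zone} $B(X)$. With probability $\xi$, put $X'$ into the \emph{spare zone} $S(X)$. Two further outcomes are obtained by exchanging $X$ and $X'$. With the remaining probability $2\mu$, put all edges between $X$ and $X'$ into the \emph{reserve}, and orient each of them independently at random. This is well defined, as $|m_X-m_{X'}|\le1/2-\theta+\delta$ by Lemma~\ref{bundles}. Call the edges between $X$ and $S(X)$ \emph{spare}.

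The average of $m_X$ over the normal blocks is $1/2\pm2\delta$. By Chernoff's bound we may assume the following.
\begin{itemize}
\item[(Z1)] $|B(X)|=(m_X-\mu\pm2\xi)n$ and $|S(X)|\ge\xi n/2$. Each vertex lies in at most $3\xi n$ spare edges.
\item[(Z2)] For each $X$, any two vertices of $V'$ have at least $\xi^3n/2$ common neighbours in $S(X)$ along spare edges.
\item[(Z3)] In the reserve, all out-degrees are $(\mu\pm\xi)n$, and every ordered pair of distinct vertices of $V'$ is joined by at least $\mu^2n/2$ directed paths of length two.
\end{itemize}

\step{Step 4: Making the embedded sets closed.}
In addition to the terminals of Lemma~\ref{cover}, call all hubs and all large vertices terminals. Each tree and each host vertex has at most $5n^c$ terminals. Root each tree at a terminal if it has one, and otherwise at an embedded vertex if it has one. An unembedded vertex is a \emph{connector} if it is the lowest common ancestor of two terminals, or if it lies on a path between two terminals and is adjacent to a large vertex. Each tree has at most $15n^c$ connectors. The degrees of all connectors sum to at most $3\delta n^2$.

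Embed the connectors greedily, using $S(X)$ for the trees of a normal block $X$ and $V'$ for exceptional trees. Connectors of the same bundle receive distinct images. We avoid vertices which already hold $n^{2c}$ connectors, or connectors of total degree more than $\sqrt\delta n$. This excludes at most $4\sqrt\delta n$ vertices. Each vertex sends at most $2\sqrt n$ used edges to $V'$, so edge conflicts exclude only $O(n^{1/2+c})$ more.

By (C3), the embedded set of each tree is now closed or empty. Each unembedded neighbour of a large vertex is a child of it with no embedded descendant. So embedding such vertices, or leaves of hubs, keeps the embedded sets closed.

\step{Step 5: Completing the exceptional trees.}
Fix $Y\subseteq V'$ with $|Y|=\theta n/4$. Form a bipartite multigraph between $Z\setminus D$ and the exceptional trees, where the two trees of $F_z$ count as a single vertex if $z\in D$. For each large vertex of a bundle of $D\cup Z_0$, other than a centre, join its image to its tree by one edge for each unembedded neighbour. For each hub of a block in $P$, add one such edge for each unembedded leaf.

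The degrees on the tree side and in $Z_0$ are at most $n/2$. In $P$ they are at most
\[
(1+\delta)(1/2+\theta/4)n+(1/2-\theta)n\le(1-\theta/2)n.
\]
The list of an edge at $z$ consists of the vertices $y\in V'\setminus Y$ such that $zy$ is unused and $y$ is unused by the relevant tree or pair of trees. Each list has size at least $(1-\theta/3)n$. So Theorem~\ref{bkw} gives each of these large vertices and hubs $w$ a set $U_w$ onto which the corresponding neighbours can be embedded.

For $z\in D$, choose disjoint sets $U_w\subseteq V'$ of the right sizes for the two centres $w$, among the vertices joined to $z$ by unused edges. There are enough such vertices by~\eqref{centres}. Each of the two trees has so far claimed at most $2\theta n$ vertices of $V'$, and no vertex is claimed by both. We give the vertices claimed by one tree to the centre of the other, and distribute the rest as needed.

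Embed the relevant neighbours of each $w$ bijectively onto $U_w$, as follows. First embed those of degree more than $\delta n/|Z|$. There are at most $|Z|/\delta$ of these in each tree, and they occur only when $|U_w|\ge\delta n/2$. So we can avoid the at most $2|Z|/\delta$ vertices where the degrees of such neighbours already sum to more than $\delta n$. Then embed the others arbitrarily. Each $y\in V'$ receives at most $|Z|$ vertices in this process, so their degrees sum to at most $3\delta n$.

Apply Lemma~\ref{greedy}, with $\eps=10\sqrt\delta$ and $\kappa=\theta/5$, to all remaining vertices of exceptional trees, taken from the root downwards. The target set is $Y$ for vertices with a neighbour embedded in $Z$, and $V'\setminus Y$ for the others. Condition (i) follows from (C2) and the bounds above. For (ii), each tree has at most $\sqrt\delta n$ vertices with target $Y$, and the trees of $F_z$ with $z\in D$ have none. The other trees use $o(n)$ vertices of $Y$ so far. Moreover, only $o(n)$ edges are used from a vertex of $Z\setminus D$ to $Y$, or from a vertex of $V'$ to $V'$.

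All exceptional trees are now embedded, and each vertex of $V'$ lies in at most $\delta^{1/5}n$ used edges.

\step{Step 6: Embedding most of the normal trees.}
Consider a normal block $X$. Decrease $d_1$ by $|X|$ to account for the leaves used inside $X$. By (Z1) we can choose integers $0\le f_i\le d_i$ with $\sum(d_i-f_i)=|B(X)|$. Then $M_X:=\sum f_i=(\mu\pm3\xi)n$. In each bundle of $X$, hold back $f_i$ leaves of $w_i$. Partition $B(X)$ randomly into sets of sizes $d_i-f_i$, and assign the vertices of the $i$th set to the index $i$. Now all edges between $X$ and $B(X)$ are used.

Some leaves were skipped because their edge was already used. There are at most $\delta^{1/5}n$ of these at each vertex of $X$. In each bundle their expected number is at most $\delta^{1/5}n$, and their number is a sum of at most $3n^c$ hypergeometric variables. So we may assume that it is at most $2\delta^{1/5}n$.

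Having done this for all $X$, apply Lemma~\ref{greedy}, with $\eps=\delta^{1/6}$ and $\kappa=\xi^3/3$, to all unembedded vertices which were not held back. We use the unused spare edges, and the target set $S(X)$ for the trees of $X$. Condition (ii) follows from (Z2).

\step{Step 7: The last leaves.}
So far the bundles of $X$ use only vertices of $X\cup B(X)\cup S(X)$. Every unused edge joins $V'$ to $Z$, or is spare, or lies in the reserve. Orient those of the first kind towards $Z$, and those between $X$ and $S(X)$ towards $X$. However the reserve is oriented, no out-neighbour of a vertex of $X$ is then used by any bundle of $X$.

By (Z1) and (Z3), each $x\in X$ has out-degree $M_X\pm10\xi n$ in the graph of unused edges. This graph has exactly $\sum_X|X|M_X$ edges, one for each leaf held back. So by (Z3) and Lemma~\ref{flow}, we can reverse unused reserve edges until each $x\in X$ has out-degree exactly $M_X$.

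For each normal block $X$, form a bipartite multigraph between $X$ and its bundles. It has one edge for each leaf held back, joining the image of its hub to its bundle. By the cyclic placement, this multigraph is $M_X$-regular. Give each edge at $x\in X$ the out-neighbourhood of $x$ as its list. Theorem~\ref{bkw} yields a proper colouring, and embedding each leaf at its colour completes the decomposition. \qed

\section{Combining the packing results}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{main}]
Add single edges to the family until it has $\binom n2$ edges. While two trees have at most $(n-1)/2$ edges together, merge them by identifying a vertex of one with a vertex of the other. It suffices to pack the resulting family, which is normalised. By Lemma~\ref{bundles} it has at most $2n$ trees.

Let $\theta_1=1/20$ and $\lambda_1\ll\theta_1$. Let $\theta_2=\lambda_1/5$, choose $c,\lambda_2\ll\theta_2$, and let $n$ be large. If at least $\lambda_2^2n^2$ edges are $n$-flexible, apply Theorem~\ref{flex}. So suppose that fewer are. If at most $\lambda_1n$ bundles have at least $0.9n$ edges, apply Theorem~\ref{stiff} with $\theta_1$ and $\lambda_1$. Otherwise, by Lemma~\ref{bundles}, every bundle has fewer than $(1-2\theta_2)n$ edges, and Theorem~\ref{stiff} applies with $\theta_2$ and $\lambda_2$.
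\end{proof}

\end{document}
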